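# Rationality of extremal rotation numbers and the Slippery Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prescribe rational translation numbers for finitely many elements of a free group acting on the circle. We prove that the possible translation numbers of any further element form a locally finite union of closed intervals with rational endpoints. Apart from an explicit degenerate case, this remains true if some generators are also required to have given irrational translation numbers, or to be conjugate to given rotations. We deduce the rationality conjectures of Calegari and Walker for arbitrary words. We also prove their Slippery Conjecture, determine all slippery points, and disprove the quantitative refinement of that conjecture.

## 1. Introduction

Let $H$ be the group of homeomorphisms of $\mathbb R$ commuting with $x\mapsto x+1$. Write $T_\alpha(x)=x+\alpha$, and let $\tau(f)=\lim f^k(0)/k$ be the translation number.

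Translation numbers play the role of characters for actions on the circle. By a theorem of Ghys [Gh], they determine a minimal action of a free group up to conjugacy. Golenishcheva-Kutuzova, Gorodetski, Kleptsyn and Volk [GGKV] showed that positive words suffice if the generators and their inverses each generate a minimal semigroup. One of their motivations was the complementary question, studied by Calegari and Walker [CW]: *which values can these characters take?*

### 1.1. Previous results

Let $w$ be an element of the free group $F(a,b)$. Following [CW], let $R(w;r,s)$ be the supremum of $\tau(\rho(w))$ over all $\rho:F(a,b)\to H$ with $\tau(\rho(a))=r$ and $\tau(\rho(b))=s$. Let $R(w;r-,s-)$ be the supremum over those $\rho$ for which $\rho(a)$ and $\rho(b)$ are conjugate to $T_r$ and $T_s$. Put $\ell_w(r,s)=h_a(w)r+h_b(w)s$, where $h_a,h_b$ are the exponent sums.

- The case $w=ab$ was solved by Jankins–Neumann [JN] and Naimi [N]. Gordenko [Go] noted that $R(ab;r,s)$ is rational for all real $r,s$.
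- Calegari and Walker proved that $R(w;r,s)$ is rational if $r,s$ are rational and $w$ contains no $a^{-1}$ or no $b^{-1}$. For positive $w$, it suffices that one of $r,s$ be rational. They approached general words through a perturbation problem, the *interval game*, but showed that this game cannot always be won.
- For positive $w$ and rational $r$, the behaviour of $R$ as $s$ increases to an integer is described in [CW] and by Chowdhury [Ch].
- Massoni and Zung [MZ] recently used contact geometry to prove rationality theorems for boundary slopes of foliations transverse to a flow. They point out that, apart from the Jankins–Neumann case, the sets studied in [CW] do not appear to arise in that setting.

Calegari and Walker made the following conjectures [CW, §§3–4]. For a positive word $w$, call $(r,s)$ *slippery* if $R(w;r',s')<R(w;r-,s-)$ for all $r'<r$ and $s'<s$.

**Rationality conjectures.** For every $w$ and all rational $r,s$, the numbers $R(w;r,s)$ and $R(w;r-,s-)$ are rational.

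**Slippery Conjecture.** If $(r,s)$ is slippery for $w$, then $R(w;r-,s-)=\ell_w(r,s)$.

**Refined Slippery Conjecture.** If $w=b^{\beta_m}a^{\alpha_m}\cdots b^{\beta_1}a^{\alpha_1}$ is positive and $R(w;r,s)=p/q$ in lowest terms, then $|R(w;r,s)-\ell_w(r,s)|\le m/q$.

### 1.2. New results

Let $F$ be free on $a_1,\dots,a_d$. Consider a set $\mathcal R\subset\operatorname{Hom}(F,H)$ defined by conditions of two kinds.

1. Some generators may be *pinned*. For a pinned generator $a_c$ we require either that $\rho(a_c)$ be conjugate to $T_{r_c}$ for a given real $r_c$, or that $\tau(\rho(a_c))=r_c$ for a given irrational $r_c$.
2. There are finitely many conditions $\alpha_j\le\tau(\rho(u_j))\le\beta_j$, where $u_j\in F$ is arbitrary and $\alpha_j\le\beta_j$ are rational.

Let $\Gamma$ be the quotient of $F$ by the relations $a_c^k=1$, for $a_c$ pinned and $kr_c\in\mathbb Z$. It is a free product of cyclic groups. Call $w\in F$ *degenerate* if its image in $\Gamma$ is trivial or conjugate to a power of a pinned generator. For such $w$, the number $\tau(\rho(w))$ is constant on $\mathcal R$ (see §2).

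**Theorem A.** *If $w$ is not degenerate, then*
$$X=\{\tau(\rho(w)):\rho\in\mathcal R\}$$
*is a locally finite union of closed intervals with rational endpoints. (Points and unbounded intervals are allowed.) Moreover, every local extremum of $\rho\mapsto\tau(\rho(w))$ on $\mathcal R$, in the $C^0$ topology, has rational value.*

Nothing similar holds for general finitely presented groups, whose relations can force irrational rotation numbers [Ca].

**Corollary B.**

1. *If $w\in F(a,b)$ is not conjugate to a power of a generator, then $R(w;r,s)$ is rational for all real $r,s$.*
2. *Pin $a,b$ to be conjugate to $T_r,T_s$. If $w$ is degenerate, then $R(w;r-,s-)=\ell_w(r,s)$. Otherwise $R(w;r-,s-)$ is rational and is attained.*
3. *For $w\in[F,F]$, the maximum of $\tau(\rho(w))$ over all $\rho:F\to H$ is rational.*

*In particular, the rationality conjectures hold.*

**Theorem C.** *Let $w$ be a nonempty positive word, and pin $a,b$ to be conjugate to $T_r,T_s$. Then $(r,s)$ is slippery if and only if $w$ is degenerate. In particular, the Slippery Conjecture holds.*

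For example, the slippery points of $abaab$ are the points with an integer coordinate and the points congruent to $(\frac12,\frac12)$ modulo $\mathbb Z^2$.

**Theorem D.** *The Refined Slippery Conjecture fails for $w=(ba)^7(b^2a^{11})^{38}$ at $(r,s)=(\frac{11}{12},\frac23)$. More strongly, for every $\varepsilon>0$ there are positive words $w$ and rational $r,s$ for which $R(w;r,s)$ has arbitrarily large denominator and $R(w;r,s)-\ell_w(r,s)>(1-\varepsilon)m$.*

The proof of Theorem A uses an ultrapower and gives no explicit bound on denominators.

### 1.3. The method

The plan of improving an irrational maximizer by a perturbation is due to Calegari and Walker. The difficulty is that a perturbation $g$ enters the word both as $g$ and as $g^{-1}$, so a gain at one place can cause a loss at another.

We follow an orbit for $q$ periods, where $p/q$ is a convergent of its translation number. At scale $1/q$, the relevant maps are affine at almost every step. We make many small perturbations, at steps whose surroundings are nearly identical. The losses can be kept small unless another part of the orbit retraces these steps in exactly the reverse order. Such retracing is impossible, because $(0,\theta,2\theta)$ and $(0,-\theta,-2\theta)$ have opposite cyclic orders when $\theta$ is irrational.

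## 2. A closing theorem and its consequences

Write $\|x\|$ for the distance from $x$ to $\mathbb Z$, and $\equiv$ for congruence modulo $1$. Words act from right to left. We use three standard facts.

- **(F1)** $\tau$ is continuous, monotone and conjugacy invariant, and $|f^k(x)-x-k\tau(f)|\le1$.
- **(F2)** $\tau(f)\ge p/q$ if and only if $f^q(x)\ge x+p$ for some $x$. The same holds with both inequalities reversed.
- **(F3)** Every $f\in H$ has conjugates arbitrarily close to $T_{\tau(f)}$. Indeed, $h=\frac1k\sum_{j=0}^{k-1}f^j\in H$ satisfies $hf-h=(f^k-\mathrm{id})/k$.

Fix $n\ge1$ and $n$-periodic sequences $c_l\in\{1,\dots,d\}$ and $\epsilon_l\in\{\pm1\}$, for $l\in\mathbb Z$. Call $l$ a *turn* if $c_{l+1}=c_l$ and $\epsilon_{l+1}=-\epsilon_l$.

**Theorem 2.1 (closing theorem).** *For $\nu\in\mathbb N$, let*
$$W^\nu(g)=C_n^\nu\, g_{c_n}^{\epsilon_n}\cdots C_1^\nu\, g_{c_1}^{\epsilon_1},\qquad g=(g_1,\dots,g_d)\in H^d,$$
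*with constants $C_i^\nu\in H$. Suppose that $\tau(W^\nu(\mathrm{id}))\to\theta$, and that $\inf_\nu\|\tau(C_i^\nu)\|>0$ at every turn $i$. Let $P^\nu\subset\mathbb R$ be finite sets of bounded cardinality.*

*Then there is a fraction $p/q\ge\theta$, equal to $\theta$ if $\theta$ is rational, with the following property. For infinitely many $\nu$ there are $x\in\mathbb R$ and $g\in H^d$, fixing $P^\nu$ pointwise, such that*
$$W^\nu(g)^q(x)>x+p.$$

Conjugating by $x\mapsto-x$ gives the same statement with both inequalities reversed. We prove Theorem 2.1 in §§3–4.

**Proof of Theorem A.** Each defining relator $a_c^k$ of $\Gamma$ is sent by every $\rho\in\mathcal R$ to the central element $T_{kr_c}$. So if $w,w'$ are conjugate in $\Gamma$, then $\rho(w)$ is conjugate to $T_m\rho(w')$ for an integer $m$ independent of $\rho$. This proves the earlier remark on degenerate words.

It also lets us assume that the nondegenerate word $w$ is cyclically reduced in the free product $\Gamma$. Thus either $w$ is a nonzero power of an unpinned generator, or it has at least two syllables, all nontrivial in $\Gamma$, and cyclically adjacent syllables use different generators.

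Let $\rho^\nu\in\mathcal R$ and $\theta_\nu=\tau(\rho^\nu(w))\to\theta$. Define
$$\rho^\nu_g(a_c)=\begin{cases}g_c^{-1}\rho^\nu(a_c)g_c&\text{if $a_c$ is pinned},\\ \rho^\nu(a_c)g_c&\text{otherwise.}\end{cases}$$
Up to cyclic permutation, $\rho_g^\nu(w)$ has the form $W^\nu(g)$. Turns occur only inside pinned syllables $g_c^{-1}\rho^\nu(a_c)^kg_c$. There the constant has translation number $kr_c\notin\mathbb Z$.

By (F2), each inequality in condition 2 is certified by a finite trajectory, read letter by letter, whose length is independent of $\nu$. Let $P^\nu$ contain all points of these trajectories. If $g$ fixes $P^\nu$, the trajectories are unchanged, so $\rho_g^\nu\in\mathcal R$. The set of such $g$ is convex and contains the identity. Theorem 2.1, its mirror image and the intermediate value theorem now give three conclusions.

- If $\theta_\nu<\theta$ for all $\nu$, then $[\theta_\nu,\theta]\subset X$ for some $\nu$.
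- If $\theta_\nu>\theta$ for all $\nu$, then $[\theta,\theta_\nu]\subset X$ for some $\nu$.
- Every irrational point of $X$ is interior to $X$. (Use a constant sequence.)

Hence $X$ is closed, and its boundary is rational and has no accumulation point. This is the first assertion.

For the second, use a constant sequence and add to $P^\nu$ a finite set that is $\varepsilon$-dense modulo $1$. Then $g$ is $2\varepsilon$-close to the identity. So an irrational value can be both increased and decreased by arbitrarily small perturbations. ∎

**Proof of Corollary B.** For (1), impose rational translation numbers by condition 2 and irrational ones by pinning, so that $\Gamma=F$. In (1) and (2), $X$ is bounded by (F1). In (3) it is bounded because multiplying the generators by integer translations does not change $\rho(w)$. Now apply Theorem A. For degenerate $w$ in (2), evaluate the constant $\tau(\rho(w))$ on the action by translations. ∎

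**Proof of Theorem C.** Suppose that $w$ is not degenerate. Then $R(w;r-,s-)$ is rational and attained. Apply Theorem 2.1 as above to a constant sequence at a maximizer. We obtain conjugates $\rho(a)=fT_rf^{-1}$ and $\rho(b)=hT_sh^{-1}$, and a point $x$, with $\rho(w)^q(x)>x+p$, where $p/q=R(w;r-,s-)$. This strict inequality survives a small decrease of $r$ and $s$. Hence $(r,s)$ is not slippery.

Suppose that $w$ is degenerate, and let $r'<r$ and $s'<s$. Choose $\rho'$ attaining $R(w;r',s')$. It exists by Theorem A, or trivially if $w$ is a power of a generator. By (F3) there are conjugates $\rho(a),\rho(b)$ of $T_r,T_s$ that are everywhere strictly greater than $\rho'(a),\rho'(b)$. Since $w$ is positive, $\rho'(w)<\rho(w)$ everywhere. Since $w$ is degenerate, $\rho(w)$ is conjugate to a translation. Therefore
$$\tau(\rho'(w))<\tau(\rho(w))=R(w;r-,s-),$$
and $(r,s)$ is slippery. The Slippery Conjecture now follows from Corollary B(2). ∎

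## 3. Reduction to a Lipschitz system

Let $t_l:\mathbb R\to\mathbb R$, for $l\in\mathbb Z$, be nondecreasing $n$-Lipschitz functions with
$$t_l(x+1)=t_l(x)+1,\qquad t_{l+n}=t_l-\theta.$$
Put $\psi_l(y)=\min t_l^{-1}(y)$. Given $g\in H^d$, define nondecreasing maps
$$G_l=t_l\circ g_{c_l}^{\epsilon_l}\circ\psi_l .$$

**Proposition 3.1.** *Suppose that at every turn $l$ we have $\psi_l(y)\not\equiv\psi_{l+1}(y)$ for almost every $y$. Let $P\subset\mathbb R$ be finite. Then there are a fraction $p/q\ge\theta$, equal to $\theta$ if $\theta$ is rational, a tuple $g\in H^d$ equal to the identity near $P$, and $y\in\mathbb R$, such that*
$$G_{nq}\cdots G_1(y)>y+p-q\theta.$$

### 3.1. Proposition 3.1 implies Theorem 2.1

By (F3), choose $h_\nu\in H$ such that $\Phi_\nu=h_\nu W^\nu(\mathrm{id})h_\nu^{-1}$ tends uniformly to $T_\theta$. Set
$$t_i^\nu=h_\nu(C_{i-1}^\nu\cdots C_1^\nu)^{-1}\quad(1\le i\le n),\qquad \phi_\nu=\frac1n\sum_{i=1}^nt_i^\nu\in H.$$
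Conjugate the constants by $\phi_\nu$, and replace $P^\nu$ by $\phi_\nu(P^\nu)$ and $h_\nu$ by $h_\nu\phi_\nu^{-1}$. This does not affect the statement to be proved. Now $\sum_i t_i^\nu=n\cdot\mathrm{id}$, so each $t_i^\nu$ is $n$-Lipschitz.

Add integers to arrange $t_i^\nu(0)\in[0,1)$, and extend the sequence by $t^\nu_{l+n}=\Phi_\nu^{-1}t_l^\nu$. Then $(t_{i+1}^\nu)^{-1}t_i^\nu$ equals $C_i^\nu$ up to an integer translation. With $G_l^\nu=t_l^\nu g_{c_l}^{\epsilon_l}(t_l^\nu)^{-1}$, we have
$$h_\nu W^\nu(g)^qh_\nu^{-1}=\Phi_\nu^q\,G_{nq}^\nu\cdots G_1^\nu.\tag{1}$$
Pass to a subsequence along which each $t_l^\nu$ converges uniformly to a function $t_l$, and $P^\nu$ converges modulo $1$ to a finite set $P$.

We check the hypothesis at a turn $i$. Suppose that $\psi_i(y)\equiv\psi_{i+1}(y)$ for infinitely many $y\in[0,1)$. The function $t_{i+1}-t_i$ is bounded, so it takes one integer value $m$ at infinitely many of the points $\psi_i(y)$. Choose $K$ such values $y_1<\dots<y_K$, and extend by $y_{j+K}=y_j+1$. Put
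$$y_j^\nu=t_i^\nu(\psi_i(y_j)),\qquad f_\nu=T_{-m}\,t_{i+1}^\nu(t_i^\nu)^{-1}.$$
Both $y_j^\nu$ and $f_\nu(y_j^\nu)$ tend to $y_j$. So for large $\nu$ we have $y_{j-1}^\nu<f_\nu(y_j^\nu)<y_{j+1}^\nu$ for all $j$, and hence $|\tau(f_\nu)|\le1/K$. But $\tau(f_\nu)\equiv-\tau(C_i^\nu)$. This is a contradiction for large $K$.

Take $p/q$, $g$ and $y$ from Proposition 3.1. For large $\nu$, $g$ fixes $P^\nu$. If $\liminf s_\nu\ge s$, then $\liminf(t_l^\nu)^{-1}(s_\nu)\ge\psi_l(s)$, and hence $\liminf G_l^\nu(s_\nu)\ge G_l(s)$. Applying this $nq$ times shows that the map (1) sends $y$ above $y+p$ for large $\nu$. ∎

### 3.2. Regular values and the rational case

Call $y$ *regular* if the following hold for all $k,l\in\mathbb Z$, with $x=\psi_l(y)$.

- **(R1)** $t_k$ is differentiable at $x$, $t_l'(x)>0$, and $x\notin P+\mathbb Z$.
- **(R2)** If $\psi_k(y)\equiv x$, then $t_k'(x)=t_l'(x)$.
- **(R3)** If $l$ is a turn, then $\psi_{l+1}(y)\not\equiv x$.

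Almost every $y$ is regular. For (R1), the Lipschitz function $t_l$ sends null sets, and also the set $\{t_l'=0\}$, to null sets. If (R1) holds and (R2) fails, then $x$ is an isolated solution of $t_k(x)-t_l(x)\in\mathbb Z$, and there are only countably many of these. Condition (R3) is the hypothesis of the proposition.

**Lemma 3.2.** *Let $u\ne1$ belong to a free group, and let $s<s'$ lie in an open interval $J$. There is an action of the group by compactly supported homeomorphisms of $J$ with $u(s)=s'$.*

*Proof.* Write $u=u_m\cdots u_1$ as a reduced word. Choose $s=s_0<\dots<s_m=s'$, and require $u_i(s_{i-1})=s_i$. Since the word is reduced, these requirements define a strictly increasing map on a finite set for each generator. Extend these maps. ∎

**Proof of Proposition 3.1 for $\theta=p/q$.** Take a regular $y$, and put $x_l=\psi_l(y)$ and $\lambda_l=t_l'(x_l)$. Regard the pairs $e_l=(c_l,\ x_l\bmod1)$ as free generators. By (R3), the word $u=e_{nq}^{\epsilon_{nq}}\cdots e_1^{\epsilon_1}$ is reduced. By (R2), $\lambda_l$ depends only on $e_l$. Use Lemma 3.2 to choose an action on $(-1,1)$ with $u(0)>0$.

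For small $\delta>0$, set
$$g_{c_l}(x_l+\delta s/\lambda_l)=x_l+\delta\, e_l(s)/\lambda_l\qquad(|s|<1,\ 1\le l\le nq).$$
Extend periodically, and by the identity elsewhere. This is well defined, and is the identity near $P$. As $\delta\to0$, the maps $s\mapsto(G_l(y+\delta s)-y)/\delta$ converge locally uniformly to $e_l^{\epsilon_l}$. Hence
$$G_{nq}\cdots G_1(y)=y+\delta u(0)+o(\delta)>y$$
for small $\delta$. ∎

## 4. The irrational case

Throughout this section, $\theta$ is irrational.

### 4.1. The orbit at scale $1/q$

By Egorov's theorem, there are sets $Y_m\subset\mathbb R/\mathbb Z$ of regular values, with measure tending to $1$, such that for $1\le i\le n$:

- the difference quotients of $t_1,\dots,t_n$ converge uniformly at the points of $\psi_i(Y_m)$;
- each of the countably many functions $t_i'(\psi_i(y))$, $\operatorname{dist}(\psi_i(y),P+\mathbb Z)$ and $\|\psi_{i+j}(y)-\psi_i(y)\|$, for $j\in\mathbb Z$, has its nonzero values on $Y_m$ bounded away from zero.

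By Birkhoff's theorem, some regular $y_0$ visits every $Y_m$ with frequency $|Y_m|$ under rotation by $\theta$. Subtracting $y_0$ from all the $t_l$, we assume that $y_0=0$. Put $x_l=\psi_l(0)$, so that $x_{i+jn}=\psi_i(j\theta)$.

We work in an ultrapower of the reals with respect to a nonprincipal ultrafilter on $\mathbb N$. Write $x\approx y$ if $x-y$ is infinitesimal, and $\operatorname{st}$ for the standard part. "Finitely many" always has its standard meaning. Let $p,q$ be represented by the numerators and denominators of the continued fraction convergents of $\theta$ that exceed $\theta$. Then
$$0<p-q\theta<1/q,\qquad \|j\theta\|>1/(2q)\quad(0<j<q).$$
By Łoś's theorem, it suffices to prove the conclusion of Proposition 3.1 for these $p,q$, with internal $g$ and $y$.

A *step* is a hyperinteger $l$ with $1\le l\le nq$. The set of steps carries the Loeb measure [L], the countably additive probability measure obtained from normalized counting measure. The cyclic shift $l\mapsto l+1$ preserves it. Null sets are contained in internal sets of arbitrarily small measure.

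Since $t_{i+jn}=t_i-j\theta$, for every hyperreal $x$ and standard $M$ we have
$$\#\{\text{steps }k:\ \|t_k(x)\|\le M/q\}\le n(4M+1).\tag{2}$$

For standard $M\in\mathbb N$, let $\mathcal G_M$ be the graph that joins steps $k,l$ if $|k-l|=1$, or if $c_k=c_l$ and $\|x_k-x_l\|\le M/q$. It is internal. It has bounded degree by (2), because $\|t_k(x_l)\|\le n\|x_k-x_l\|$. We use three kinds of sets of steps.

- A *component* is a connected component of $\bigcup_M\mathcal G_M$. It is countable.
- A *line* is a set $\{l+j:j\in\mathbb Z\}$, with $j$ standard.
- A *station* is a class of the equivalence relation "$c_k=c_l$ and $q\|x_k-x_l\|$ is finite".

By bounded degree, the union of the components that meet a given null set is null. We may therefore discard all such components. We first discard those of $1$ and $nq$.

For almost every step $l=i+jn$, the point $j\theta$ lies in ${}^*Y_m$ for some standard $m$. So we may assume that every step $l$ of every remaining component has the following properties.

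- **(T1)** For every step $k$ and finite $\xi$,
$$q\big(t_k(x_l+\xi/q)-t_k(x_l)\big)\approx t_k'(x_l)\,\xi .$$
Also $\lambda_l:=\operatorname{st}t_l'(x_l)>0$, and $x_l$ is not infinitely close to $P$ modulo $1$.
- **(T2)** If $j$ is standard and $\|x_{l+j}-x_l\|\approx0$, then $x_{l+j}\equiv x_l$.

For each station $v$, take a copy $L_v$ of $\mathbb R$ and a base step $b\in v$. The point $\xi\in L_v$ represents $x_b+\xi/q$. For $k\in v$, write $x_k\equiv x_b+\xi_k/q$ with $\xi_k$ finite, and define an affine map
$$A_k:\mathbb R\to L_v,\qquad A_k(s)=\operatorname{st}\xi_k+s/\lambda_k.$$
By (T1), this is the rescaled form of $s\mapsto\psi_k(s/q)$. We call $s$ the *level*, and we call the map $A_k$ the *letter* of $k$. Steps in different stations have different letters.

The transition maps $A_k^{-1}A_l$ within a station do not depend on its base. The finite balls about a step $l$ in the graphs $\mathcal G_M$, with their order, signs, stations and transition maps, depend measurably on $l$. The sets and functions to which we apply measure theory below are defined from these data by countably many operations, so they are measurable.

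Fix the interval of levels $I=(0,4)$.

**Lemma 4.1.**

1. *A bounded subset of $L_v$ meets $A_k(I)$ for only finitely many $k$. In particular, each letter occurs finitely often.*
2. *Steps in the same line and the same station have the same letter. Consecutive steps with the same letter have the same sign.*
3. *There are no steps $k,l$ such that $l+j$ and $k-j$ lie in the same station for each $j=0,\dots,2n$.*

*Proof.* (1) If $A_k(s)=\xi$, then $q\|t_k(x_b)\|\le|s|+n|\xi|+1$ by (T1). Apply the bound (2).

(2) By (T2), two such steps satisfy $x_k\equiv x_l$. Now use (R2) and (R3).

(3) Otherwise $t_l$ sends $(x_l,x_{l+n},x_{l+2n})$ to $(0,\theta,2\theta)$, while $t_k$ sends it infinitely close to $(0,-\theta,-2\theta)$ modulo $1$. These are triples of distinct points of the circle with opposite cyclic orders. This is impossible, since both maps are monotone of degree one. ∎

### 4.2. From the affine model to an actual perturbation

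Fix a component. A *perturbation* is a compactly supported homeomorphism $\gamma$ of the disjoint union $\bigsqcup_vL_v$ over its stations. Given $\gamma$, the step $k$ acts on levels by
$$\gamma_k=A_k^{-1}\gamma^{\epsilon_k}A_k .$$

**Lemma 4.2.** *Let $\gamma$ be a perturbation. Let $k_1<\dots<k_m$ be finitely many steps, including every $k$ for which $A_k(I)$ meets the support of $\gamma$. Suppose that $s_0,\dots,s_m\in I$ satisfy*
$$s_j\le\gamma_{k_j}(s_{j-1})\quad(1\le j\le m),\qquad s_m>s_0+1.$$
*Then the conclusion of Proposition 3.1 holds.*

*Proof.* The support of $\gamma$ involves finitely many stations, and in each it lies in $[-M,M]$ for some standard $M$. For each such station, with base $b$, set
$$g_{c_b}(x_b+\xi/q)=x_b+{}^*\gamma(\xi)/q\qquad(|\xi|\le M).$$
Extend periodically, and by the identity elsewhere. The arcs used for any one $g_c$ are disjoint. By (T1), they avoid a neighbourhood of $P$.

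Put $\widetilde G_k(s)=qG_k(s/q)$. If $k$ belongs to one of these stations, (T1) gives $\widetilde G_k(s)\approx\gamma_k(\operatorname{st}s)$ for finite $s$.

Let $k$ be any other step, possibly in a discarded component. Suppose that $\widetilde G_k(s)\ne s$ for some $s\in{}^*I$. Then $\psi_k(s/q)\equiv x_b+\xi/q$ for one of the bases $b$, with $c_k=c_b$ and $|\xi|\le M$. Hence $q\|t_k(x_b)\|\le4+nM$, and by (2) there are only finitely many such $k$. If $t_k'(x_b)$ were not infinitesimal, (T1) would show that $t_k$ crosses an integer within a finite multiple of $1/q$ from $x_b$. Then $k$ would belong to the station of $b$. So $t_k'(x_b)\approx0$, and (T1) gives $\widetilde G_k(s)\approx s$.

Thus all but finitely many $\widetilde G_k$ are exactly the identity on ${}^*I$. Those with $k\notin\{k_1,\dots,k_m\}$ move its points at most infinitesimally. By monotonicity and a finite induction, the image of $s_0$ after step $k_j$ is at least $s_j$ minus an infinitesimal. The same bound holds, with $s_m$, after the last step. Therefore $\widetilde G_{nq}\cdots\widetilde G_1(s_0)>s_0+1$. Since $p-q\theta<1/q$, we may take $y=s_0/q$. ∎

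### 4.3. No part of the orbit cancels

Write $[A]$ for the letter $A$ regarded as a free generator. For a finite set $\mathcal A$ of letters of a component, and a step $l$ of that component, define
$$\pi_{\mathcal A}(l)=\prod_{k\le l,\ A_k\in\mathcal A}[A_k]^{\epsilon_k}\in F(\mathcal A),$$
with later steps on the left. The product is finite by Lemma 4.1(1). These elements are compatible under deletion of letters. So they define an element $\pi(l)$ of the inverse limit of the groups $F(\mathcal A)$.

**Lemma 4.3.** *After a null set of steps is discarded, $\pi$ is injective on each component.*

*Proof.* Say that the step $k$ *crosses the edge* $\{\pi(k-1),\pi(k)\}$, from $\pi(k-1)$ to $\pi(k)$. An edge determines its letter, so it is crossed finitely often. By Lemma 4.1(2), consecutive steps cross different edges. Call $l$ *old* if $\pi(l)=\pi(l')$ for some $l'<l$ in its component, and *new* otherwise. We must show that no step is old.

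First we claim:

$(*)$ *If $l$ is old, an earlier step crosses the edge of $l$ in the opposite direction.*

Let $\mathcal A\ni A_l$. The steps in $(l',l]$ with letters in $\mathcal A$ trace a closed path in the Cayley tree of $F(\mathcal A)$. So some $k\in(l',l)$ has $A_k=A_l$, $\epsilon_k=-\epsilon_l$ and $\pi_{\mathcal A}(k)=\pi_{\mathcal A}(l-1)$. The set of such $k$ is finite and nonempty, and it decreases as $\mathcal A$ grows. Hence one $k$ works for all $\mathcal A$. This proves $(*)$.

The step $k$ in $(*)$ is not $l-1$, and $\pi(k)=\pi(l-1)$. So if $l$ is old, then $l-1$ is old. The shift preserves a probability measure, so the converse holds almost everywhere. After discarding a null set, each line is entirely old or entirely new.

By $(*)$, the first step $k$ to cross a given edge is new. Hence $k-1$ is also new. Distinct new steps have distinct values of $\pi$. It follows that, for a new step $l$, the only edges at $\pi(l)$ are those crossed by $l$ and $l+1$.

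Suppose that some step is old. By $(*)$, some edge is crossed in both directions. Let $k$ be its first crossing, and let $l$ cross it in the opposite direction. The line of $k$ is new, and $\pi(l)=\pi(k-1)$. The step $l+1$ crosses an edge at $\pi(k-1)$ other than the edge of $k$. It must therefore cross the edge of $k-1$ backwards. Inductively, $l+j$ and $k-j$ cross the same edge for every $j\ge0$. This contradicts Lemma 4.1(3). ∎

### 4.4. Many copies of one configuration

To a step $l$ we attach the following data.

- $S=\{l,\dots,l+2n\}$.
- $Q$ is the finite set of steps $k$ for which $A_k(I)$ meets $\bigcup_{e\in S}A_e(I)$.
- $\mathcal A$ is the set of letters in the ball of radius $M$ about $l$ in $\mathcal G_M$. Here $M$ is least such that $\pi_{\mathcal A}$ is injective on $Q\cup(Q-1)$. It exists by Lemma 4.3.
- $D=\bigcup_{A\in\mathcal A}A(I)$.
- $E$ is the finite set of steps $k$ for which $A_k(I)$ meets $D$.

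Injectivity forces the letters of $S$ to lie in $\mathcal A$. Hence $S\subset Q\subset E$. Also, $E$ contains every occurrence of every letter of $\mathcal A$.

The *shape* of $l$ consists of:

- the ordered set $E$, up to isomorphism, with its signs, its partition into stations, the position of $l$, and the subset of steps with letters in $\mathcal A$;
- the least $M'$ such that $E$ lies in the ball of radius $M'$ about $l$ in $\mathcal G_{M'}$;
- the transition maps between steps of $E$ in the same station.

The shape is a measurable function with values in a countable disjoint union of Euclidean spaces. Apply Poincaré recurrence to a countable base of this space. We obtain a step $l$, and steps $l_1<l_2<\cdots$ on its line, whose shapes converge to the shape of $l$.

Fix this $l$ and its data. Let $D_i,E_i$ be the corresponding sets for $l_i$. We may assume that the discrete parts of all the shapes agree. Write $e(i)\in E_i$ for the step corresponding to $e\in E$. Since $\mathcal G_{M'}$ has bounded degree, we may pass to a subsequence for which the $E_i$ are pairwise disjoint. The $D_i$ are then pairwise disjoint as well: if $D_i$ met $D_{i'}$, some step of $E_{i'}$ would belong to $E_i$.

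By Ramsey's theorem, we may also assume that the relative order of the steps of $E_i$ and $E_{i'}$ is the same for all $i<i'$. For $e<e'$ in $E$, there are then three possibilities:

- $e(i)<e'(i')$ for all $i,i'$;
- $e(1)<e'(1)<e(2)<e'(2)<\cdots$;
- $\cdots<e(2)<e'(2)<e(1)<e'(1)$.

The last two cases occur exactly when the two sequences are monotone in the same direction and each eventually passes every term of the other. This defines an equivalence relation on $E$ whose classes are intervals. We call them *blocks*. A block is *forward* or *backward* according as its sequences increase or decrease.

Thus the steps of $\bigcup_iE_i$ come in the following order: all copies of the first block, then all copies of the second block, and so on. The copies of a forward block come in increasing order of $i$, and those of a backward block in decreasing order.

The set $S$ lies in one forward block. Number the blocks $B_j$ in order, by consecutive integers, so that this block is $B_0$. For $e\in B_0$ and $i\ge2$ we have $l_{i-1}<e(i)<l_{i+1}$, so $e(i)$ lies on the line of $l$. Apply Lemma 4.1(2) and let $i\to\infty$. We obtain:
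$$\text{steps of $B_0$ in the same station have the same letter.}\tag{3}$$

**Lemma 4.4.**

1. *The product of the $[A_e]^{\epsilon_e}$ over those $e\in B_0$ with $A_e\in\mathcal A$ is nontrivial.*
2. *Let $j\ne0$, and let $\sigma$ be an increasing affine map with $\sigma(I)\cap I\neq\emptyset$. Put $\mathcal A\sigma=\{A\circ\sigma:A\in\mathcal A\}$ and*
$$u=\prod_{e\in B_0}[A_e]^{\epsilon_e},\qquad u'=\prod_{e\in B_j}[A_e\sigma]^{\epsilon_e},$$
*omitting all letters outside $\mathcal A\cup\mathcal A\sigma$. Then $u'u\ne1$ in $F(\mathcal A\cup\mathcal A\sigma)$.*

*Proof.* A trivial word admits a noncrossing pairing of its letters into inverse pairs, and each pair encloses a trivial subword. Suppose that the word in (1) or (2) is trivial, and choose such a pairing. Every step of $S$ appears in the word, and its partner lies in $Q$.

Suppose that a step of $S$ is paired within $B_0$, and call the pair $k<k'$. Delete the letters outside $\mathcal A$ from the subword running from $k$ to $k'$. Since $B_0$ is an interval of $E$, and $E$ contains all occurrences of $\mathcal A$, we obtain $\pi_{\mathcal A}(k-1)=\pi_{\mathcal A}(k')$. This contradicts the choice of $\mathcal A$, and proves (1).

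In (2), the steps $l,\dots,l+2n$ must therefore be paired with steps $k_0>\dots>k_{2n}$ of $B_j$. The subword strictly between $k_{i+1}$ and $k_i$ is trivial. Deleting its letters outside $\mathcal A\sigma$ gives $\pi_{\mathcal A}(k_{i+1})=\pi_{\mathcal A}(k_i-1)$. Hence $k_{i+1}=k_i-1$. So $l+i$ and $k_0-i$ lie in the same station for $0\le i\le2n$, contrary to Lemma 4.1(3). ∎

### 4.5. Raising the level in one block

A *state* assigns a level $z_j\in I$ to each block $B_j$. A *move* is defined as follows. Choose a perturbation $\gamma$ supported in $D$, and let $U_j$ be the composition, in order, of the maps $\gamma_e$ for $e\in B_j$. Replace $z$ by a state $z'$ with
$$z_j'\le U_j(z_j)\quad(B_j\text{ forward}),\qquad z_j=U_j(z_j')\quad(B_j\text{ backward}).$$
We require all intermediate levels in these compositions to lie in $I$.

For $j\ne0$, let $\Sigma_j$ be the finite set of affine maps $A_e^{-1}A_{e'}$, where $e\in B_j$ and $e'\in B_0$ lie in the same station. The *obstacles* of a state are the numbers $\sigma^{-1}(z_j)$, for $j\ne0$ and $\sigma\in\Sigma_j$. They are the levels at which a step of $B_0$ reaches one of the points $A_e(z_j)$.

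Choose an initial state with $z_j\in(0,1)$ for $j\le0$ and $z_j\in(2,3)$ for $j>0$, strictly decreasing in $j$ within each of these two ranges. By avoiding finitely many proper affine subspaces, arrange that $z_0$ is not an obstacle and that the following hold.

- **(G1)** Let $e\in B_j$ and $e'\in B_{j'}$, with $j,j'\ne0$. Then $A_e(z_j)=A_{e'}(z_{j'})$ only if $j=j'$ and $A_e=A_{e'}$.
- **(G2)** Different pairs $(j,\sigma)$ give different obstacles.

Choose pairwise disjoint open intervals $Z_j$ about the initial levels, each contained in $(0,1)$ or $(2,3)$. Take them so small that (G1) and (G2) hold whenever $z_j\in Z_j$ for all $j\neq0$.

**Lemma 4.5.** *Finitely many moves lead to a state with $z_0>3$ and $z_j\in Z_j$ for all $j\ne0$.*

*Proof.* We use the following construction. Let $J$ be an open interval. Suppose that we have finitely many increasing affine maps $A$ whose images $A(J)$ are disjoint subsets of $D$. Given compactly supported homeomorphisms $f_A$ of $J$, there is a perturbation equal to $Af_AA^{-1}$ on each $A(J)$ and to the identity elsewhere.

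*Sliding.* Let $s\in I$ not be an obstacle. Choose an open interval $J\subset I$ about $s$ containing no obstacle. By (3), different letters of $B_0$ send $J$ to disjoint intervals. These intervals contain no point $A_e(z_j)$ with $e\in B_j$ and $j\ne0$. Apply the construction to the letters of $B_0$ that belong to $\mathcal A$. By Lemmas 4.4(1) and 3.2, one move takes $z_0$ from any point of $J$ to any larger point of $J$, and leaves the other levels fixed. By compactness, we can slide $z_0$ upwards across any compact subinterval of $I$ without obstacles.

*Passing an obstacle.* Let $s^*=\sigma^{-1}(z_j)$ be the first obstacle above $z_0$, and suppose that $s^*\le3$. Choose a small open interval $J\subset I$ about $s^*$, lying above $z_0$, with $\sigma(J)\subset Z_j$. By (G2), we may assume that all other obstacles stay outside $J$ as $z_j$ ranges over $\sigma(J)$.

If $B_j$ is forward, slide $z_0$ to a point of $J$ below $s^*$. Then use the trivial perturbation to lower $z_j$ within $\sigma(J)$ until $\sigma^{-1}(z_j)<z_0$.

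Suppose that $B_j$ is backward. Consider the set of affine maps
$$\mathcal B=\{A_e:e\in B_0\}\cup\{A_e\sigma:e\in B_j\}.$$
Distinct members of $\mathcal B$ have distinct values at $s^*$. For two of the first kind this follows from (3), and for two of the second kind from (G1). In the mixed case, suppose that $A_{e'}(s^*)=A_e\sigma(s^*)$, with $e'\in B_0$ and $e\in B_j$. Then $A_e^{-1}A_{e'}\in\Sigma_j$ gives the obstacle $s^*$. By (G2) it equals $\sigma$, so $A_{e'}=A_e\sigma$.

By (G1) and (G2), these values also differ from all points $A_e(z_{j'})$ with $e\in B_{j'}$ and $j'\ne0,j$. Shrink $J$ so that the intervals $A(J)$, for $A\in\mathcal B$, are disjoint and avoid those points.

Apply the construction to $\mathcal B\cap(\mathcal A\cup\mathcal A\sigma)$. The corresponding intervals lie in $D$, because $J$ and $\sigma(J)$ lie in $I$. On $J$ we then have
$$U_0=u,\qquad \sigma^{-1}U_j\sigma=u',$$
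where $u,u'$ are the words of Lemma 4.4(2), evaluated on the $f_A$. The levels of all other blocks are fixed.

By Lemmas 4.4(2) and 3.2, choose the $f_A$ so that $u'u(s^*)>s^*$. By continuity, $u(s)>u'^{-1}(s^*)$ for some $s<s^*$ in $J$. First slide $z_0$ to $s$, and then make this move. The new value of $z_0$ is $u(s)$. The obstacle has moved to $u'^{-1}(s^*)$, which is smaller.

In both cases, the number of obstacles above $z_0$ drops by one. The new $z_0$ is not an obstacle, and the other levels remain in their intervals $Z_j$. After finitely many repetitions, and a last slide if necessary, we have $z_0>3$. ∎

### 4.6. End of the proof of Proposition 3.1

Let $z(0),\dots,z(K)$ be the states given by Lemma 4.5, and let $\gamma^1,\dots,\gamma^K$ be the perturbations used. Form a chain of levels by going through the blocks in order.

- Traverse a forward block $B_j$ a total of $K$ times, using $\gamma^1,\dots,\gamma^K$. This leads from $z_j(0)$ to $z_j(K)$.
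- Traverse a backward block using $\gamma^K,\dots,\gamma^1$. This leads from $z_j(K)$ to $z_j(0)$.

By the choice of the $Z_j$, and because $z_0(K)>3$, each block ends above the level at which the next one starts. We lower the level accordingly. We obtain a finite chain in $I$ that starts below $1$ and ends above $2$. Each level is at most the image of the preceding level under the relevant map $\gamma^i_e$.

Lower the last level slightly, then the preceding one by a much smaller amount, and so on. By continuity, this makes all the inequalities strict.

For each station $v$ meeting $E$, let $e$ be the first step of $E\cap v$. Identify $L_v$ with the corresponding space for $E_i$ by the map $A_{e(i)}A_e^{-1}$. Since the shapes converge, under these identifications $A_{e'(i)}\to A_{e'}$ for every $e'\in E$.

Take $i_0$ large, and transplant $\gamma^i$ to the stations of $E_{i_0+i}$, for $1\le i\le K$. Its support lies in $D_{i_0+i}$. The strict inequalities of the chain persist when each $A_e$ is replaced by the appropriate $A_{e(i_0+i)}$.

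The transplanted perturbations have disjoint supports, so they combine into one perturbation $\gamma$. The interval $A_k(I)$ meets $D_i$ only if $k\in E_i$. By §4.4, the steps of $E_{i_0+1}\cup\dots\cup E_{i_0+K}$ occur in exactly the order used in the chain. Thus Lemma 4.2 applies.

This completes the proof of Proposition 3.1, and hence of Theorem 2.1, Theorem A, Corollary B and Theorem C. ∎

## 5. The refined conjecture is false

We use the Calegari–Walker formula ([CW, §3.2]; see also [Ch, Proposition 2.2]). Let $w$ be positive, and let $p_1/q_1$ and $p_2/q_2$ be nonnegative reduced fractions. Consider a periodic bi-infinite string with $q_1$ letters $X$ and $q_2$ letters $Y$ per period. Let $a$ move a position to the first $X$ at or after it, and then $p_1$ letters $X$ further. Define $b$ in the same way, using $Y$ and $p_2$. Then $R(w;p_1/q_1,p_2/q_2)$ is the maximum, over all such strings, of the average displacement of $w$, measured in periods.

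**Proof of Theorem D.** Choose integers $2\le Q<B$ and $N\ge1$. Put $c=B-Q$ and $M=B(B-1)+1$, and choose an integer $A>Bc$. Let
$$w=(ba)^M(b^{c+1}a^{A-c})^N,\qquad r=1-\frac1A,\qquad s=1-\frac1B.$$
Thus $m=M+N$.

In a given string, number the $X$'s consecutively, and likewise the $Y$'s. Let $\phi(j)$ be the index of the first $X$ after $Y_j$. Let $\chi(i)$ be the index of the first $Y$ after $X_i$. On the indices of the $Y$'s, the words $b^{c+1}a^{A-c}$ and $ba$ act as $U+AB$ and $V+2B$, where
$$U(j)=\chi(\phi(j)+c)-c-1,\qquad V(j)=\chi(\phi(j)-1)-1.$$
Both $U$ and $V$ are nondecreasing and commute with $j\mapsto j+B$.

*Upper bound.* We claim that $V^MU^N(j)\le j-M$ for every string. If no two $Y$'s are adjacent, then $\chi(\phi(j))=j+1$ and $\chi(i+1)\le\chi(i)+1$. So $U(j)\le j$ and $V(j)=j-1$, and the claim follows.

Otherwise there are at most $B-1$ runs of $Y$'s per period. The map $V$ sends each $Y$ to the last $Y$ of the preceding run. Hence $V^M(j)\le j-1-B^2$. Since $A>Bc$, some run of $X$'s has length greater than $c$. If $Y_{j_0}$ immediately precedes it, then $U(j_0)\le j_0$. So $U^N(j)\le j+B$ for all $j$, and the claim follows again.

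*Lower bound.* For the string with period $(XY)^BX^{A-B}$, we have $V(j)=j-1$, and $U(j)=\min(j,Q-1)$ for $0\le j<B$. The map $V^MU^N+B(B-1)$ therefore has the orbit
$$Q-2\mapsto Q-3\mapsto\cdots\mapsto-1\mapsto Q-2-B,$$
which loses one period in $Q$ iterations.

With the integer $Z=AN+2M-(B-1)$, the two bounds give
$$Z-\frac1Q\le R(w;r,s)\le Z-\frac1B .$$
So the denominator $q$ of $R(w;r,s)$ is at least $Q$. Substituting the exponent sums of $w$ gives
$$R(w;r,s)-\ell_w(r,s)\ \ge\ N\Big(\frac{c+1}B-\frac cA\Big)+\frac MA+\frac1B-\frac1Q .$$

For $Q=2$, $B=3$, $A=12$ and $N=38$, the right side is $271/12$. On the other hand, $m/q\le45/2=270/12$. This is the stated counterexample.

In general, take $A=B^2$. The coefficient of $N$ is then at least $1-Q/B$. Given $Q$ and $\varepsilon$, choose $B>\max(Q,Q/\varepsilon)$, and then take $N$ large. This proves the second assertion. ∎
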